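\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Optimal Minkowski-Type Inequalities]{Optimal Minkowski-Type Inequalities in Cartan-Hadamard 3-Spaces and Santal\'o's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Santal\'o's inequality $M^2\geq 16\pi S+4S^2$ between total mean curvature and area holds for convex surfaces of area $S\leq 2\pi$ in every Cartan-Hadamard 3-space with curvature at most $-1$, and that $M\geq \frac{\pi}{2}S+4\pi$ when $S\geq 8$. The threshold $2\pi$ and the coefficient $\pi/2$ are optimal. This improves estimates of Ghomi-Spruck and Hong. We also solve Santal\'o's problem in hyperbolic 3-space for all sufficiently large areas: the flat double disk is the only minimizer.
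\end{abstract}

\maketitle

\section{Introduction}

For a closed convex surface $\Gamma$, let $S=S(\Gamma)$ be its area and $M=M(\Gamma):=\int_\Gamma H\,d\mu$ its \emph{total mean curvature}, where $H$ is the trace of the second fundamental form $\II$. Minkowski \cite{minkowski} showed that $M\geq\sqrt{16\pi S}$ in $\RR^3$. Santal\'o \cite{santalo} asked whether spheres also minimize $M$ for given $S$ in hyperbolic space $\HH^3$, that is, whether
\begin{equation}\label{eq:santalo}
M\geq\sqrt{16\pi S+4S^2}.
\end{equation}
This is true for horo-convex surfaces \cite{gww}, but an example of Naveira and Solanes shows that it can fail for convex ones, see \cite{natario}.

We study the problem in a \emph{Cartan-Hadamard 3-space} $N$, a complete simply connected Riemannian 3-manifold with sectional curvature $K\leq a\leq 0$. Ghomi and Spruck \cite{gs} settled the case $a=0$, so we rescale to $a=-1$. Their estimate then reads
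\begin{equation}\label{eq:gs}
M\geq\sqrt{16\pi S+2S^2}.
\end{equation}
Hong \cite{hong1} refined it to
\begin{equation}\label{eq:hong}
M\geq\sqrt{16\pi S+2S^2+2\eta(V)^2},
\end{equation}
where $V$ is the enclosed volume and $\eta(V)$ is the area of the sphere in $\HH^3$ enclosing volume $V$. By Kleiner's theorem \cite{kleiner}, $\eta(V)\leq S$, with equality only for domains isometric to hyperbolic balls. We show that $\eta(V)$ can be replaced by $S$ up to area $2\pi$, and we find the correct growth rate for large area. Put
\[
q(c):=\frac{\arccos c}{\sqrt{1-c^2}},\qquad q(1):=1,\qquad Q(c):=c+q(c).
\]
On $[0,1]$ the function $Q$ increases from $\pi/2$ to $2$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a smooth strictly convex surface bounding a domain $\Omega$ in a Cartan-Hadamard 3-space $N$ with curvature $K\leq-1$. Then
\begin{equation}\label{eq:main}
M\geq
\begin{cases}
\sqrt{16\pi S+4S^2}, & S\leq 2\pi,\\
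\sqrt{24\pi S}, & 2\pi\leq S<8,\\
\frac{\pi}{2}S+4\pi, & S\geq 8.
\end{cases}
\end{equation}
For $S\leq 2\pi$, equality holds only if $\Omega$ is isometric to a ball in $\HH^3$. Moreover, for every value of $S$,
\begin{equation}\label{eq:main-vol}
M\geq\sqrt{16\pi S+4S^2}-\bigl(2-Q(2V/S)\bigr)S.
\end{equation}
\end{thm}

The inequalities extend to all convex surfaces by the approximation in \cite[Section 3]{gs}. They give the following bounds with no restriction on the area.

\begin{cor}\label{cor:main}
Every convex surface in a Cartan-Hadamard 3-space with curvature $K\leq-1$ satisfies
\begin{equation}\label{eq:cor}
M>\frac{\pi}{2}S\qquad\text{and}\qquad M\geq\sqrt{16\pi S+(2\pi-4)S^2}.
\end{equation}
The constant $\pi/2$ is optimal, even in $\HH^3$.
\end{cor}

The earlier lower bounds for $\inf M/S$ in $\HH^3$ were $1$, due to Gallego and Solanes \cite{gallego-solanes}, and $\sqrt2$, from \eqref{eq:gs} or \eqref{eq:hong}.

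\emph{Santal\'o's problem} asks for the compact convex sets in $\HH^3$ that minimize $M$ for given $S$. A planar convex set is allowed; for it, $S$ is twice the area and $M$ is $\pi$ times the perimeter. The Naveira-Solanes example is the \emph{flat double disk}, a round disk in a totally geodesic plane, whose total mean curvature is
\[
D(S):=\sqrt{2\pi^3S+\tfrac{\pi^2}{4}S^2}.
\]
As reported in \cite{hong2}, Guan suggested that the minimizer might always be a sphere or a flat double disk. Hong \cite{hong2} disproved this on an interval of areas by truncating balls. We show that the suggestion is correct for small and for large areas.

\begin{thm}\label{thm:santalo}
Consider compact convex sets in $\HH^3$ with given surface area $S$.
\begin{enumerate}[(i)]
\item Balls minimize $M$ if and only if $S\leq 2\pi$.
\item There is a constant $S_0$ such that $M\geq D(S)$ whenever $S\geq S_0$. Equality then holds only for the flat double disk.
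\end{enumerate}
\end{thm}

We do not solve Santal\'o's problem completely. The minimizers for $2\pi<S<S_0$ remain unknown, the constant $S_0$ is not explicit, and (ii) is proved only in $\HH^3$. However, \eqref{eq:main} is within $7\%$ of the minimum for every area. Near balls of area greater than $2\pi$, inequality \eqref{eq:hong} remains better than Theorem \ref{thm:main}. Section \ref{sec:compare} gives the comparison.

Among related results, Wei and Zhang \cite{wz} proved the quermassintegral inequalities for all convex bodies in hyperbolic space. In $\HH^3$ their bound for $M-2V$ in terms of $S$ is that of Brendle, Guan and Li, which is weaker than \eqref{eq:hong} by \cite[Section 4]{hong1}. In $\RR^3$, Minkowski's inequality was recently extended to mean-convex surfaces \cite{fm,ll}.

The proofs in \cite{gs,hong1} use harmonic mean curvature flow. We use instead an extremal convex function on $\Omega$, which solves a degenerate Monge-Amp\`ere equation. Such equations have been applied to Euclidean curvature integrals in \cite{trudinger,cw}. As in \cite{kleiner,gs,hong1}, the constant $4\pi$ comes from the Gauss-Bonnet theorem. Here it is applied to the tangent planes of the level sets, and the curvature terms are controlled by the Einstein tensor.

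\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
A smooth closed surface is \emph{strictly convex} if $\II>0$, where $\II(v,v)=\langle\nabla_v\nu,v\rangle$ and $\nu$ is the outward unit normal. The metric of $N$ is $g$, and $d_y$ is the distance from a point $y$. The letter $C$ denotes positive constants that may change from line to line.

\subsection{Facts about the Functions $q$ and $Q$}
For $-1<c\leq1$ and $0<\theta<\pi$,
\[
q(c)=\int_0^\infty\frac{dt}{c+\cosh t},\qquad q(\cos\theta)=\frac{\theta}{\sin\theta}.
\]
Thus $q$ is smooth, decreasing and uniformly convex, with $q(0)=\pi/2$, $q'(0)=-1$ and $q'(1)=-1/3$. In particular $Q$ is increasing on $[0,1]$, and
\begin{equation}\label{eq:Q}
Q(c)\geq\frac{\pi}{2}+\frac{c^2}{C}\qquad(-1<c\leq1).
\end{equation}
The Cauchy--Schwarz inequality gives $2(q')^2<qq''$, so $1/q$ is strictly concave. Comparing it with its tangent lines at $1$ and $0$, we obtain
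\begin{equation}\label{eq:q}
q(c)\geq\frac{3}{2+c},\qquad q(c)\geq\frac{\pi^2}{2\pi+4c}.
\end{equation}
The first of these is the classical Cusa-Huygens inequality. It is strict for $c<1$.

\subsection{Notation and Facts about Unit Vector Fields}
Set
\[
\cR:=\Ric-\tfrac12\operatorname{Scal}g-g.
\]
For a unit vector $v$ we have $\cR(v,v)=-K(v^\perp)-1$. Hence $\cR\geq0$. Also $\dv\cR=0$ by the contracted Bianchi identity.

Given a unit vector field $Z$ on an open subset of $N$, define the 2-forms
\begin{gather*}
\omega_0(v,w):=\det(Z,v,w),\qquad \omega_2(v,w):=\det(Z,\nabla_vZ,\nabla_wZ),\\
\omega_1(v,w):=\det(Z,\nabla_vZ,w)+\det(Z,v,\nabla_wZ).
\end{gather*}
Then $\omega_0=\iota_Z\vol$ and $\omega_1=\iota_P\vol$, where $P:=(\dv Z)Z-\nabla_ZZ$. If $Z$ is normal to a foliation with principal curvatures $k_1,k_2$, the Ricci identity gives
\begin{equation}\label{eq:divP}
\dv Z=k_1+k_2,\qquad \dv P=2k_1k_2-\Ric(Z,Z).
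\end{equation}
By the Gauss equation, the curvature form of the plane bundle $Z^\perp$ is
\[
\omega_E:=\omega_2-\omega_0-\iota_{\cR Z}\vol .
\]
If $Z\neq-\nu$ everywhere on a convex surface $\Gamma$, then $Z^\perp|_\Gamma$ is isomorphic to $T\Gamma$. Thus
\begin{equation}\label{eq:euler}
d\omega_E=0,\qquad\int_\Gamma\omega_E=4\pi.
\end{equation}

\begin{lem}\label{lem:boundary}
Suppose that the angle $\theta$ between $Z$ and $\nu$ is less than $\pi$ along a surface $\Gamma$. Let $Y:=q(\cos\theta)Z^\top$, where $Z^\top$ is the part of $Z$ tangent to $\Gamma$, and let $f$ be a unit vector orthogonal to $Z$ and $\nu$. Then
\begin{equation}\label{eq:boundary}
\begin{split}
H+\dv_\Gamma Y=\langle P,\nu\rangle&+\bigl(q(\cos\theta)-\cos\theta\bigr)\langle\nabla_fZ,f\rangle\\
&+(1-\theta\cot\theta)\,\II(f,f).
\end{split}
\end{equation}
The coefficients satisfy $q(\cos\theta)-\cos\theta\geq0$ and $1-\theta\cot\theta\geq\theta^2/3$.
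\end{lem}

\begin{proof}
The field $Y$ is smooth. Where $\theta=0$, both sides equal $\dv Z$. Elsewhere write $Z=\cos\theta\,\nu+\sin\theta\,e$ and $e'=\cos\theta\,e-\sin\theta\,\nu$. Then $Y=\theta e$, and
\begin{align*}
\dv_\Gamma Y&=e(\theta)+\theta\langle\nabla_fe,f\rangle,\\
\langle\nabla_eZ,e'\rangle&=e(\theta)+\II(e,e),\\
\langle\nabla_fZ,f\rangle&=\cos\theta\,\II(f,f)+\sin\theta\,\langle\nabla_fe,f\rangle,\\
\langle P,\nu\rangle&=\langle\nabla_eZ,e'\rangle+\cos\theta\,\langle\nabla_fZ,f\rangle.
\end{align*}
Eliminating $e(\theta)$ and $\langle\nabla_fe,f\rangle$ gives \eqref{eq:boundary}. The last statement follows from $q\geq1$ and the power series of $\theta\cot\theta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{sec:main}

All the inequalities follow from one estimate.

\begin{prop}\label{prop:key}
Under the assumptions of Theorem \ref{thm:main}, there are numbers $\kappa>1$ and $c\in[2V/S,1]$ such that
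\begin{equation}\label{eq:key}
M\geq\frac{4\pi+cS}{\kappa}+\kappa\,q(c)S.
\end{equation}
\end{prop}

For a constant $\kappa>0$ and a function $\psi$, we write
\begin{equation}\label{eq:B}
B[\psi]:=\nabla^2\psi-\kappa(g-d\psi\otimes d\psi)
=\frac{\nabla^2e^{\kappa\psi}-\kappa^2e^{\kappa\psi}g}{\kappa e^{\kappa\psi}}.
\end{equation}
We will find $\kappa$ and a function $u$ which, in a weak sense, satisfies $B[u]\geq0$ and $\det B[u]=0$ in $\Omega$, and $|\nabla u|=1$ on $\Gamma$.

\begin{proof}[Proof of Proposition \ref{prop:key}]
\hfill\\
\textbf{Step 1: The extremal function}

We claim that there are $\kappa>1$ and a 1-Lipschitz function $u$ on $\overline\Omega$ with the following properties.
\begin{enumerate}[(a)]
\item Along every unit speed geodesic in $\overline\Omega$, $u''\geq\kappa(1-(u')^2)$ in the viscosity sense. In particular $u$ is convex and $(e^{\kappa u})''\geq\kappa^2e^{\kappa u}$.
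\item There are no point $x\in\overline\Omega$ and $C^2$ function $\psi$ near $x$ such that $|\nabla\psi(x)|<1$, $B[\psi](x)>0$, and $u-\psi$ has a local minimum on $\overline\Omega$ at $x$.
\end{enumerate}

We use Perron's method \cite{cil} with a vanishing discount. For $\eps>0$, let $\mathcal S_\eps$ be the set of 1-Lipschitz functions $v$ on $\overline\Omega$ satisfying $v''\geq\eps v(1-(v')^2)$ along unit speed geodesics, in the viscosity sense. Fix a closed ball $\overline B_{r_0}(o)\subset\Omega$, and let $L$ be the diameter of $\Omega$. By Hessian comparison,
\[
d_o-L+\eps^{-1}\coth L\in\mathcal S_\eps.
\]
If $v\in\mathcal S_\eps$, then the maximum of $v-2d_o^2/r_0$ over $\overline B_{r_0}(o)$ is attained at an interior point $x$. Testing along a geodesic through $x$ orthogonal to $\nabla d_o^2$ gives $\eps v(x)\leq C$, with $C$ independent of $\eps$ and $v$. Hence $u_\eps:=\sup\mathcal S_\eps$ is finite. It belongs to $\mathcal S_\eps$, being a supremum of subsolutions, and
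\[
\coth L-\eps L\leq\eps u_\eps\leq C+\eps L.
\]
Along a sequence $\eps\to0$, the functions $\eps u_\eps$ converge uniformly to a constant $\kappa\geq\coth L$, and $u_\eps-u_\eps(o)$ converges uniformly to a function $u$. Stability of subsolutions gives (a).

Suppose that $x$ and $\psi$ are as in (b). Subtract a small multiple of $d_x^2$ from $\psi$ and add a constant. We then find a small closed ball $W$ about $x$ such that $|\nabla\psi|<1$ and $B[\psi]>0$ on $W$, $\psi(x)>u(x)$, and $\psi<u$ on $\p W\cap\overline\Omega$. For small $\eps$ in our sequence, replace $u_\eps$ on $W\cap\overline\Omega$ by $\max\{u_\eps,\psi+u_\eps(o)\}$. The new function belongs to $\mathcal S_\eps$ and exceeds $u_\eps$ at $x$. This contradiction proves (b).

\smallskip
\textbf{Step 2: The gradient at the boundary}

Call $\xi\in T_xN$ a \emph{subgradient} at $x\in\overline\Omega$ if $u(\exp_xv)\geq u(x)+\langle\xi,v\rangle$ whenever $\exp_xv\in\overline\Omega$. In this case (a) and ODE comparison give, for small such $v$,
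\begin{equation}\label{eq:support}
u(\exp_xv)\geq\psi_\xi(\exp_xv):=u(x)+\frac1\kappa\log\Bigl(\cosh\kappa|v|+\langle\xi,v\rangle\frac{\sinh\kappa|v|}{|v|}\Bigr).
\end{equation}
The function $\psi_\xi$ is smooth near $x$, with $\nabla\psi_\xi(x)=\xi$ and $B[\psi_\xi](x)=0$.

Since $\Gamma$ is strictly convex, it has a defining function $\rho$, negative in $\Omega$, with $\nabla^2\rho>0$ along $\Gamma$. If $x\in\Gamma$ had a subgradient with $|\xi|<1$, then $\psi_\xi+t\rho$ would contradict (b) for small $t>0$, provided that
\[
\nabla^2\rho+\kappa(\xi\otimes d\rho+d\rho\otimes\xi)>0\quad\text{at }x.
\]
This condition is achieved by replacing $\rho$ with $\rho+C\rho^2$. Thus all subgradients on $\Gamma$ have norm at least $1$. Limits of subgradients are subgradients. So for every $\delta>0$,
\begin{equation}\label{eq:collar}
\text{all subgradients at points close to $\Gamma$ have norm greater than $1-\delta$.}
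\end{equation}

\smallskip
\textbf{Step 3: Smoothing}

Identify $N$ with $\RR^3$ by a global chart, and write $D$ for coordinate derivatives. By (a), $e^{\kappa u}$ is locally semiconvex in the chart, and $\nabla^2e^{\kappa u}\geq\kappa^2e^{\kappa u}g$ as measures. Define $u_j$ by letting $e^{\kappa u_j}$ be the standard mollification of $e^{\kappa u}$ at scale $1/j$. The last inequality is linear, its second order part has constant coefficients, and $u$ is Lipschitz. Hence, by \eqref{eq:B},
\begin{equation}\label{eq:smooth}
B[u_j]\geq-o(1)g,\qquad|\nabla u_j|\leq1+o(1),\qquad\nabla^2u_j\geq-o(1)g,
\end{equation}
uniformly on compact subsets of $\Omega$ as $j\to\infty$. In particular, if $x_j\to x\in\Omega$, then every limit of $\nabla u_j(x_j)$ is a subgradient at $x$.

Put $v_j:=u_j+\Lambda|x|^2$ and $v:=u+\Lambda|x|^2$, where $\Lambda$ is large and depends only on $\Omega$ and $\kappa$. In coordinates
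\[
B[u_j]=D^2v_j-\cA(x,Dv_j),
\]
where $\cA$ is a smooth symmetric matrix function, bounded and at least $3I$ on the relevant range. Let $\Omega'\Subset\Omega$ be geodesically convex. We have $\exp_x^{-1}y=y-x+O(|y-x|^2)$ on $\overline\Omega$. So for large $j$, \eqref{eq:smooth} gives $D^2v_j\geq2I$ on $\Omega'$ and
\[
v_j(y)\geq v_j(x)+Dv_j(x)\cdot(y-x)+|y-x|^2\qquad(x,y\in\Omega').
\]
Thus $Dv_j$ maps $\Omega'$ injectively into a fixed ball, and
\begin{equation}\label{eq:minors}
\int_{\Omega'}\bigl(1+|B[u_j]|+|\operatorname{cof}B[u_j]|\bigr)\leq C\int_{\Omega'}\det D^2v_j\,dx\leq C,
\end{equation}
with $C$ independent of $\Omega'$.

Next, let $\beta$ be continuous with compact support in $\{(x,\xi)\in T\Omega:|\xi|<1\}$. We claim that
\begin{equation}\label{eq:MA}
\lim_{j\to\infty}\int\beta(x,\nabla u_j)\det B[u_j]=0.
\end{equation}
By a partition of unity, assume that $\beta$ is supported over a coordinate ball $W\Subset\Omega$. Let $v_j^*(\zeta):=\max_{x\in\overline W}(\zeta\cdot x-v_j(x))$, and define $v^*$ in the same way. The maps $Dv_j^*$ are uniformly Lipschitz and converge locally uniformly to $Dv^*$. After the substitution $\zeta=Dv_j(x)$, the integral becomes
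\[
\int\tilde\beta(Dv_j^*,\zeta)\det\bigl(I-\cA(Dv_j^*,\zeta)D^2v_j^*\bigr)\,d\zeta,
\]
where $\tilde\beta$ is $\beta$ in the new variables, times a smooth density. The determinant is a linear combination of minors of $D^2v_j^*$ with uniformly convergent coefficients. By weak continuity of minors, the integral converges to the same expression with $v^*$ in place of $v_j^*$.

By \eqref{eq:smooth}, $0\leq D^2v^*\leq\cA^{-1}$ at almost every $\zeta$ with $\tilde\beta\neq0$. Suppose that the determinant is nonzero at such a point, at which $Dv^*$ is differentiable. Set $x=Dv^*(\zeta)$, and choose a symmetric matrix $F$ with $D^2v^*(\zeta)<F<\cA^{-1}$. The inequality $v(y)\geq\zeta'\cdot y-v^*(\zeta')$ with $\zeta'=\zeta+F^{-1}(y-x)$ gives
\[
v(y)\geq v(x)+\zeta\cdot(y-x)+\tfrac12F^{-1}(y-x)\cdot(y-x)
\]
for $y$ near $x$. Since $F^{-1}>\cA(x,\zeta)$, this contradicts (b). So the limiting integrand vanishes almost everywhere, and \eqref{eq:MA} follows.

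\smallskip
\textbf{Step 4: The Gauss-Bonnet estimate}

Fix a small $\eps>0$. Since $\int^1dt/(1-t)$ diverges, there are $\delta\in(0,\eps)$ and a smooth non-decreasing function $h$ with
\[
h=0\text{ on }[0,\tfrac12],\qquad h=1\text{ on }[1-\delta,\infty),\qquad(1-t)h'(t)\leq\eps.
\]
Let $\Gamma'=\p\Omega'$ be a strictly convex inner parallel surface of $\Gamma$, at distance less than $\eps$, such that \eqref{eq:collar} applies on $\overline\Omega\setminus\Omega'$. Write
\[
p:=|\nabla u_j|,\qquad Z:=\nabla u_j/p.
\]
For large $j$ we have $p>1-\delta$ on a fixed neighborhood of $\Gamma'$. By \eqref{eq:collar}, all minimum points of $u$ lie in $\Omega'$. So for large $j$, the direction from any point of $\Gamma'$ to a minimum point makes an obtuse angle with both $Z$ and $\nu$. Hence $Z\neq-\nu$ on $\Gamma'$.

By \eqref{eq:smooth}, there are constants $k=\kappa-o(1)>1$ such that the regular level sets of $u_j$ in $\overline{\Omega'}$ have principal curvatures $k_1,k_2\geq k$. Consider
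\[
\omega:=k\omega_1-(1+k^2)\omega_0-\omega_E=\iota_{\cR Z}\vol-(\omega_2-k\omega_1+k^2\omega_0).
\]
From \eqref{eq:divP}, \eqref{eq:euler} and $\Ric\leq-2g$, we get
\begin{align*}
\frac{d\omega}{\vol}&\geq2k(k_1k_2+1)-(1+k^2)(k_1+k_2)\\
&=2k(k_1-k)(k_2-k)+(k^2-1)(k_1+k_2-2k)\geq0.
\end{align*}
The form $\omega_2-k\omega_1+k^2\omega_0$ sends $(v,w)$ to $\det(Z,\nabla_vZ-kv,\nabla_wZ-kw)$. Since $\nabla_v\nabla u_j=dp(v)Z+p\nabla_vZ$, it follows that
\[
dp\wedge(\omega_2-k\omega_1+k^2\omega_0)=p^{-2}\det\widetilde B\,\vol,
\]
where $\widetilde B:=\nabla^2u_j-kp(g-Z\otimes Z)$. Stokes' theorem for the smooth form $h(p)\omega$ now gives
\begin{equation}\label{eq:stokes}
\int_{\Gamma'}\omega\geq\int_{\Omega'}\cR\bigl(Z,\nabla h(p)\bigr)-\int_{\Omega'}\frac{h'(p)}{p^2}\det\widetilde B.
\end{equation}

For the first term, let $\tilde h(t):=\int_t^\infty h'(s)s^{-1}ds$. Then $0\leq\tilde h\leq2$, and $\tilde h(p)$ is smooth and vanishes on $\Gamma'$. Using $\dv\cR=0$ and $\cR\geq0$, we obtain
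\[
\int_{\Omega'}\cR\bigl(Z,\nabla h(p)\bigr)=-\int_{\Omega'}\cR\bigl(\nabla u_j,\nabla\tilde h(p)\bigr)
=\int_{\Omega'}\tilde h(p)\langle\cR,\nabla^2u_j\rangle\geq-o(1).
\]
For the second term, note that
\[
\widetilde B-B[u_j]=(\kappa-kp)(g-Z\otimes Z)+\kappa(1-p^2)Z\otimes Z,
\]
which has norm at most $C(1-p)+o(1)$ where $h'(p)\neq0$. By \eqref{eq:minors} and the choice of $h$, replacing $\widetilde B$ by $B[u_j]$ changes the integral by at most $C\eps+o(1)$, with $C$ independent of $\eps$. The resulting integral tends to $0$ by \eqref{eq:MA}, because $h'(p)=0$ near $\Gamma'$. Thus \eqref{eq:stokes} and \eqref{eq:euler} yield
\begin{equation}\label{eq:flux}
k\int_{\Gamma'}\langle P,\nu\rangle\geq4\pi+(1+k^2)\int_{\Gamma'}\cos\theta-C\eps-o(1).
\end{equation}

\smallskip
\textbf{Step 5: Passing to the limit}

Integrate \eqref{eq:boundary} over $\Gamma'$, and use $\langle\nabla_fZ,f\rangle\geq k$, $\II\geq0$ and \eqref{eq:flux}. This gives
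\[
kM(\Gamma')\geq4\pi+\int_{\Gamma'}\bigl(\cos\theta+k^2q(\cos\theta)\bigr)-C\eps-o(1).
\]
Let $c'$ be the mean value of $\cos\theta$ on $\Gamma'$. By Jensen's inequality, the integral is at least $(c'+k^2q(c'))S(\Gamma')$. Moreover $|p-1|\leq\eps$ on $\Gamma'$ for large $j$, and by \eqref{eq:smooth},
\[
\int_{\Gamma'}p\cos\theta=\int_{\Omega'}\Delta u_j\geq2\kappa V(\Omega')-o(1).
\]
Now let $\eps\to0$, choosing $j=j(\eps)$ large enough at each stage. Along a subsequence $c'\to c\in[2V/S,1]$, and \eqref{eq:key} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
\hfill\\
\textbf{Step 1: The inequalities}

By \eqref{eq:key}, the AM--GM inequality and \eqref{eq:q},
\begin{equation}\label{eq:amgm}
M^2\geq4Sq(c)(4\pi+cS)\geq12S\,\frac{4\pi+cS}{2+c}.
\end{equation}
The last fraction is at least $(4\pi+S)/3$ if $S\leq2\pi$, and at least $2\pi$ if $S\geq2\pi$. This proves the first two cases of \eqref{eq:main}. Since $\kappa>1$ and $q(c)\geq c\geq0$, we have $\kappa q(c)+c/\kappa\geq Q(c)\geq\pi/2$. So for $S\geq8$, the second inequality in \eqref{eq:q} gives
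\[
M\geq8\Bigl(\frac{\pi/2+c}{\kappa}+\kappa q(c)\Bigr)+(S-8)\Bigl(\kappa q(c)+\frac c\kappa\Bigr)\geq8\pi+\frac\pi2(S-8),
\]
which is the third case. For every $S$,
\begin{align*}
M&\geq\frac{4\pi+S}{\kappa}+\kappa S+\Bigl(\kappa(q(c)-1)-\frac{1-c}{\kappa}\Bigr)S\\
&\geq\sqrt{16\pi S+4S^2}+(Q(c)-2)S.
\end{align*}
As $c\geq2V/S$, this proves \eqref{eq:main-vol}.

Both inequalities in \eqref{eq:cor} follow from \eqref{eq:main}. This is immediate for $S<8$. For $S\geq8$ use the identity
\[
\bigl(\tfrac\pi2S+4\pi\bigr)^2-16\pi S-(2\pi-4)S^2=\bigl(\tfrac{4-\pi}{2}S-4\pi\bigr)^2.
\]
Thin neighborhoods of large flat double disks show that $\pi/2$ is optimal.

\smallskip
\textbf{Step 2: Equality case}

Suppose that $S\leq2\pi$ and $M^2=16\pi S+4S^2$. Then equality holds throughout \eqref{eq:amgm}, so
\[
c=1,\qquad\kappa^2S=4\pi+S,\qquad M=2\kappa S.
\]
Since $c'\to1$, the tangential gradient of $u_j$ on $\Gamma'$ tends to $0$ in $L^2$. Hence $u$ is constant on $\Gamma$. Each $x\in\Gamma$ has a subgradient $\xi$ with $|\xi|\leq1$, obtained as a limit from the interior. By \eqref{eq:support}, $\psi_\xi|_\Gamma$ has a local maximum at $x$. Thus $\xi$ is normal to $\Gamma$ and $\kappa g-\langle\xi,\nu\rangle\II\leq0$ on $T_x\Gamma$. Therefore $\II\geq\kappa g$, and $M=2\kappa S$ forces $\II=\kappa g$.

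The Gauss-Bonnet theorem now gives $\int_\Gamma\cR(\nu,\nu)=\kappa^2S-S-4\pi=0$. Since $\cR\geq0$, we have $\cR\nu=0$ on $\Gamma$. So $\int_\Omega\langle\cR,\nabla^2d_o^2\rangle=0$ by the divergence theorem, and $\cR=0$ in $\Omega$. The convex domain $\Omega$ thus has constant curvature $-1$ and embeds isometrically in $\HH^3$. Its boundary is umbilic, so it is a ball.
\end{proof}

\section{Proof of Theorem \ref{thm:santalo}}\label{sec:santalo}

\subsection{Balls}
Theorem \ref{thm:main} shows that balls minimize for $S\leq2\pi$. For the converse we use truncated balls, following Hong \cite{hong2}.

Take a ball of radius $R$ and put $s=\sinh^2R$. Cut off, by a plane, a cap of angular radius $\alpha$ as seen from the center. The new face has radius $d$ and the edge has exterior angle $\theta$, where $\sinh d=\sinh R\sin\alpha$ and $\tan\theta=\cosh R\tan\alpha$. Up to errors $O(\alpha^6)$, the changes in $S$ and $M$ are
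\begin{align*}
2\pi\bigl(\cosh d-1-s(1-\cos\alpha)\bigr)&=-\tfrac\pi4s(1+s)\alpha^4,\\
2\pi\bigl(\theta\sinh d-(1-\cos\alpha)\sinh2R\bigr)&=-\tfrac\pi6\sqrt{s(1+s)}\,(1+4s)\alpha^4.
\end{align*}
So the truncated ball satisfies
\[
M^2-16\pi S-4S^2=\tfrac{4\pi^2}{3}s(1+s)(1-2s)\alpha^4+O(\alpha^6),
\]
locally uniformly in $R$. This is negative for $4\pi s>2\pi$ and small $\alpha$. Varying $R$, we obtain counterexamples to \eqref{eq:santalo} of every area $S>2\pi$. This proves (i).

\subsection{Flat double disks}
Part (ii) follows from a stability estimate.

\begin{prop}\label{prop:disk}
Every smooth strictly convex body $\Omega\subset\HH^3$ with sufficiently large surface area satisfies
\[
M\geq D(S)+e^{-2\operatorname{diam}\Omega}\,V.
\]
\end{prop}

Indeed, the estimate extends by continuity to all compact convex sets of large area. If $M=D(S)$, then $V=0$, so the set is planar. It is then a disk by the equality case of the isoperimetric inequality in $\HH^2$.

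We will use the weak continuity of support measures, see \cite{kohlmann} and \cite[Section 2.2]{wz}. It says that $d\mu$ and $H\,d\mu$, viewed as measures on pairs $(x,\nu)$, extend continuously to all compact convex sets in $\HH^3$. For a planar set they count the area twice and the boundary length $\pi$ times. For a segment, $H\,d\mu$ is $2\pi$ times length. These measures are local, so continuity also holds for local convergence of closed convex sets.

\begin{proof}[Proof of Proposition \ref{prop:disk}]
Suppose that the estimate fails along a sequence of bodies with $S\to\infty$. We omit the index and pass to subsequences freely. Constants are independent of the index, and $o(1)$ refers to the sequence.

Let $2R$ be the diameter of $\Omega$. Choose hyperboloid coordinates $(X_0,\dots,X_3)$ so that a diameter has endpoints $(\cosh R,\pm\sinh R,0,0)$. On $\Omega$ we have $X_0\cosh R+|X_1|\sinh R\leq\cosh2R$, and therefore
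\begin{equation}\label{eq:box}
X_0\leq2\cosh R,\qquad|X_1|\leq\sinh R.
\end{equation}
Hence $S,V\leq Ce^{2R}$, so $R\to\infty$ and $M\leq\frac\pi2S+2\pi^2+o(1)$.

For a unit field $Z$ as in Lemma \ref{lem:boundary}, define a measure on $\Gamma$ by
\begin{equation}\label{eq:lambda}
\begin{split}
d\lambda_Z&:=\bigl(Q(\cos\theta)-\tfrac\pi2+(1-\theta\cot\theta)\II(f,f)\bigr)d\mu\\
&\geq C^{-1}\bigl(\cos^2\theta+\theta^2\,\II(f,f)\bigr)d\mu,
\end{split}
\end{equation}
where we used \eqref{eq:Q}. We first show that $\Omega$ is thin. We then find $Z$ for which $\lambda_Z(\Gamma)$ is at most a constant times the thickness, and prove that this is impossible.

\smallskip
\textbf{Step 1: Pointed limits}

For an interior point $y$, take $Z=\nabla d_y$ and write $\lambda_y$ for $\lambda_Z$. Then \eqref{eq:boundary} becomes
\begin{equation}\label{eq:radial}
H+\dv_\Gamma Y=Q(\cos\theta)\coth d_y+(1-\theta\cot\theta)\II(f,f).
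\end{equation}
Integration gives
\begin{equation}\label{eq:budget}
\lambda_y(\Gamma)+\frac\pi2\int_\Gamma(\coth d_y-1)\,d\mu\leq M-\frac\pi2S\leq2\pi^2+o(1).
\end{equation}

First, the inradius of $\Omega$ is bounded. To see this, let $y$ be the center of a large inscribed ball. On a ray from $y$, take the last point $x$ with $B_1(x)\subset\Omega$. This unit ball touches $\Gamma$ at a point $z$ with $\angle yxz\geq\pi/2$. The formula for the angle of parallelism gives $\cos\theta\geq\tanh1$ at $z$. Near $z$, the surface lies between the unit ball and its tangent plane. So $\cos\theta\geq1/2$ on a part of $\Gamma\cap B_1(z)$ of area at least $1/C$. If the inradius were unbounded, different rays would give arbitrarily many disjoint such parts, contrary to \eqref{eq:budget}.

Next, suppose that $x\in\Omega$ and an interior point $y$ are chosen along the sequence so that
\begin{equation}\label{eq:far}
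d(x,y)\to\infty,\qquad\lambda_y(B_\rho(x))\to0\quad\text{for every fixed }\rho.
\end{equation}
We claim that every pointed limit $L$ of $(\Omega,x)$ is a plane or a horodisk in a plane. The fields $\nabla d_y$ converge to $\nabla b$ for a Busemann function $b$, and $L$ contains the ray in the direction $-\nabla b$ from each of its points. Suppose that $L$ has interior points. By \eqref{eq:lambda}, $\nabla b$ is tangent to $\p L$ almost everywhere. Then $L$ is invariant under the flow of $\nabla b$ and contains arbitrarily large balls, which is impossible. So $\dim L\in\{1,2\}$. For every smooth $\zeta$ with compact support, \eqref{eq:radial} and \eqref{eq:far} give
\[
\int_\Gamma\bigl(\zeta(H-\tfrac\pi2)-\langle\nabla\zeta,Y\rangle\bigr)d\mu\to0.
\]
If $\dim L=1$, this limit is $2\pi\int_L\zeta$, a contradiction. If $\dim L=2$, then $\dv_L\nabla b=1$, and the limit is $\pi\int_{\p L}\zeta(1-\langle\nabla b,\nu_L\rangle)$, where $\nu_L$ is the outward normal of $L$ in its plane. So $\nu_L=\nabla b$ almost everywhere on $\p L$, which proves the claim.

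Since $\lambda_y(\Gamma)$ is bounded and $R\to\infty$, the pigeonhole principle gives points $x$ on the diameter satisfying \eqref{eq:far}. A horodisk contains arbitrarily large disks. So by a diagonal argument we can choose new interior points $y$ such that $(\Omega,y)$ converges to a plane. On a doubled plane through $y$, the integral of $\frac\pi2(\coth d_y-1)$ equals $2\pi^2$. Hence $\lambda_y(\Gamma)\to0$ by \eqref{eq:budget}. It follows that, for any choice of $x\in\Omega$, every pointed limit of $(\Omega,x)$ is a plane or a horodisk.

We need two consequences. The limit at the midpoint of the diameter is a plane, since it contains a complete geodesic. Also, a horodisk contains a disk of fixed radius about the midpoint of any of its segments of length $2$. So there is $c_0>0$ with the following property.
\begin{itemize}
\item[($*$)] Let $x$ be a point of the diameter at distance at least $1$ from its ends. The section of $\Omega$ through $x$ orthogonal to the diameter contains two points at distance $c_0$ from $x$ which subtend an angle $\pi-o(1)$ at $x$, uniformly in $x$.
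\end{itemize}

\smallskip
\textbf{Step 2: The thickness}

Use Klein coordinates $x_i=X_i/X_0$. Rotate about the $x_1$-axis so that
\[
w:=\max_\Omega|x_3|
\]
is as small as possible. By Step 1, $w\to0$ and $\Omega$ converges to the unit disk in $\{x_3=0\}$. Outside the hyperbolic unit ball about the origin, $\Omega$ subtends a solid angle at most $Cw$. Inside this ball its volume is at most $Cw$. Hence
\begin{equation}\label{eq:vol}
V\leq Cwe^{2R}.
\end{equation}

Let $t_\Omega(x_1,x_2)$ be the Euclidean length of the vertical chord of $\Omega$ over $(x_1,x_2)$. Let $x_3=\ell^\pm(x_1,x_2)$ be the tangent planes at the ends of the chord over $0$. The affine function $\ell^+-\ell^-$ is non-negative on the disk of radius $1/2$, so it is at most $3t_\Omega(0)$ on the unit disk. Thus $|x_3-\ell^+|\leq3t_\Omega(0)$ on $\Omega$. If $x\in\Omega$, then $(x_1,0,0)\in\Omega$ by \eqref{eq:box}. Subtracting the two estimates gives $|x_3-x_2\,\p_2\ell^+|\leq6t_\Omega(0)$ on $\Omega$. So $w\leq6t_\Omega(0)$ by the choice of rotation. Therefore $t_\Omega/w$ converges locally uniformly on the open unit disk to a concave function $t$ with
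\begin{equation}\label{eq:t}
0\leq t\leq2,\qquad t(0)\geq1/6.
\end{equation}

\smallskip
\textbf{Step 3: A Bonnesen-type estimate}

Put $R':=R+w$ and $o_\tau:=(\cosh\tau,0,\sinh\tau,0)$. By \eqref{eq:box}, $X_1^2+X_3^2<\sinh^2R'$ on $\Omega$. So $\Omega$ lies in the open tube of radius $R'$ about the geodesic $\tau\mapsto o_\tau$. The forward hemispheres of the spheres $\p B_{R'}(o_\tau)$ foliate this tube, and so do the backward hemispheres. Let $Z^+$ and $Z^-$ be their outward unit normals, and set $Z:=Z^\pm$ on $\{\pm X_2>0\}$. We will show that
\begin{equation}\label{eq:cost}
\lambda_Z(\Gamma)\leq Cw.
\end{equation}

On a forward hemisphere with $\tau\geq0$ we have $X_0\geq\cosh\tau\cosh R'$. So by \eqref{eq:box}, the forward leaves that meet $\Omega\cap\{X_2\geq0\}$ satisfy
\begin{equation}\label{eq:tau}
\tau\geq-R',\qquad\tanh\tau\leq\sqrt3/2,
\end{equation}
and $\tau=-R'$ occurs only at the origin. At a point of $\Gamma$, the origin is thus interior both to $\Omega$ and to the ball bounded by the leaf. Hence $\theta<\pi$. The same holds for $Z^-$ by symmetry.

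Let $\Pi:=\{X_2=0\}$, with unit normal $\mathbf n$ pointing into $\{X_2>0\}$, and let $r$ be the distance from the origin. On $\Pi$,
\[
Z^\pm=\alpha\,\p_r\pm\sigma\mathbf n,\qquad\alpha:=\frac{\tanh r}{\tanh R'},\qquad\sigma:=\sqrt{1-\alpha^2}\leq\frac1{\cosh r},
\]
and $\int_0^{R'}\sigma\,dr=\frac\pi2\tanh(R'/2)$.

For $Z^+$ we have $|\nabla\tau|=1/\cos\gamma$, where $\gamma$ is the angle at $o_\tau$ measured from the forward axis. So $\nabla_ZZ$ is the gradient of $-\log\cos\gamma$ along the leaves. On $\Pi$ it is a non-negative multiple of $\sigma\p_r-\alpha\mathbf n$. Also $\dv(\nabla_ZZ)=2/\sinh^2R'$ by \eqref{eq:divP}. The divergence theorem on the two halves of $\Omega$, together with \eqref{eq:vol}, gives
\[
\int_\Gamma\langle\nabla_ZZ,\nu\rangle\leq\frac{2V}{\sinh^2R'}\leq Cw.
\]
Let $\Sigma:=\Gamma\cap\Pi$, and let $m$ be its unit conormal in $\Gamma$ pointing into $\{X_2>0\}$. Integrating \eqref{eq:boundary} over the two halves of $\Gamma$, we obtain
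\begin{equation}\label{eq:halves}
M\geq\frac\pi2S\coth R'+\lambda_Z(\Gamma)+\int_\Sigma\langle Y^+-Y^-,m\rangle\,ds-Cw.
\end{equation}

Write $\nu=\cos\chi\,\nu_\Sigma+\sin\chi\,\mathbf n$, where $\nu_\Sigma$ is the outward normal of $\Sigma$ in $\Pi$. Put $b:=\alpha\langle\p_r,\nu_\Sigma\rangle\geq0$ and $q_\pm:=q(b\cos\chi\pm\sigma\sin\chi)$. Since $q$ is convex and decreasing,
\begin{align*}
\langle Y^+-Y^-,m\rangle&=\sigma\cos\chi\,(q_++q_-)+b\sin\chi\,(q_--q_+)\\
&\geq2\sigma\cos\chi\;q(b\cos\chi)\geq\pi\sigma\cos\chi-2\sigma b.
\end{align*}
Let $\vartheta$ be the polar angle in $\Pi$. Then $\langle\p_r,\nu_\Sigma\rangle ds=\sinh r\,d\vartheta$, so
\[
\int_\Sigma\sigma b\,ds\leq2\int_\Sigma\tanh^2r\,d\vartheta\leq Cw.
\]
Here the last integral is twice the Euclidean area of $\Omega\cap\Pi$.

At a point $z\in\Sigma$ with $r<R$ we claim that
\[
|\sin\chi|\leq E(r):=\min\Bigl\{1,\frac{Cwe^r}{\min\{1,R-r\}}\Bigr\}.
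\]
We may assume that $we^r$ is small. Points of $\Omega$ at bounded distance from $z$ satisfy $|X_3|\leq Cwe^r$. So by ($*$), the section of $\Omega$ through $z$ orthogonal to the diameter contains two nearby points with $\pm X_2\geq\min\{1,R-r\}/C$. (Near an end of the diameter, join the points given by ($*$) to that end.) Both points lie on the inner side of the tangent plane at $z$, which gives the claim.

On $[0,R-1]$ we have $\sigma E^2\leq Ce^{-r}\min\{1,w^2e^{2r}\}$. On $[R-1,R-w]$ we have $\sigma\leq Ce^{-R}\sqrt{R-r}$, so $\sigma E^2\leq Cw/\sqrt{R-r}$. Hence $\int_0^R\sigma E^2dr\leq Cw$. The curve $\Sigma$ consists of four arcs, on each of which $r$ takes all values in $[2w,R]$. Therefore
\begin{align*}
\int_\Sigma\langle Y^+-Y^-,m\rangle\,ds&\geq4\pi\int_{2w}^R\sigma(1-E^2)\,dr-Cw\\
&\geq2\pi^2\tanh\frac{R'}2-Cw.
\end{align*}
The function $S\mapsto\frac\pi2S\coth R'+2\pi^2\tanh(R'/2)$ is the tangent line of the concave function $D$ at $4\pi(\cosh R'-1)$. So \eqref{eq:halves} yields $M\geq D(S)+\lambda_Z(\Gamma)-Cw$. By assumption and \eqref{eq:vol}, $M\leq D(S)+Cw$. This proves \eqref{eq:cost}.

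\smallskip
\textbf{Step 4: Passing to Euclidean quantities}

From now on $\nu$, $A$ and $dA$ denote the Euclidean outward normal, second fundamental form and area element of $\Gamma$ in Klein coordinates. Let $e_1,e_2,e_3$ be the standard basis, and set
\[
\nu':=(\nu_1,\nu_2),\quad p:=x\cdot\nu>0,\quad\delta:=\sqrt{1-|x|^2},\quad U:=\Gamma\cap\{x_2>9/10\}.
\]
Each horizontal section of $\Gamma$ has length at most $2\pi$ and total curvature $2\pi$. So the coarea formula gives
\begin{equation}\label{eq:coarea}
\int_\Gamma|\nu'|\,dA\leq4\pi w,\qquad\int_\Gamma A(\nu\times e_3,\nu\times e_3)\,dA\leq4\pi w.
\end{equation}
Since $p$ is the support function of $\Omega$ at $\nu$, and $\Omega$ tends to the unit disk,
\begin{equation}\label{eq:p}
p\geq(1-o(1))|\nu'|-w.
\end{equation}

The leaves have equation $\cosh\tau-x_2\sinh\tau=\delta\cosh R'$. With $T:=\tanh\tau$, a Euclidean normal to the leaves is
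\[
n:=x-\frac{\delta^2T}{1-Tx_2}\,e_2.
\]
The vector $\xi:=\nu\times n$ is tangent to $\Gamma$ and to the leaf, so it is parallel to $f$. On $U$, \eqref{eq:box} gives $\sin\gamma=X_0\sqrt{x_1^2+x_3^2}/\sinh R'\leq9/10$. Hence the hyperbolic gradient of $\tau$ is bounded there, and $|D\tau|\leq C\delta^{-2}$. Using \eqref{eq:tau} and $D_\xi\tau=0$, we find on $U$ that
\begin{equation}\label{eq:n}
|Dn|\leq C,\qquad|x\cdot\xi|\leq C\delta^2|\xi|,\qquad D_\xi n=\xi+O(\delta^2)e_2.
\end{equation}

Let $J$ be the linear map that multiplies the radial component of a vector by $\delta$ and fixes the orthogonal component. The hyperbolic norm of a covector $\zeta$ is $\delta|J\zeta|$. Therefore
\[
d\mu=\delta^{-3}|J\nu|\,dA,\qquad\II=\frac{A}{\delta|J\nu|},
\]
and $\theta$ is the Euclidean angle between $J\nu$ and $Jn$. We have $|J\nu|\leq1$, $|Jn|\leq C\delta$, and
\[
|J\nu\times Jn|\geq\delta|\xi|,\qquad J\nu\cdot Jn=\delta^2\,\frac{p-T\nu_2}{1-Tx_2}.
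\]
In particular $\theta\geq|\xi|/C$. By \eqref{eq:n}, the hyperbolic length of $\xi$ is at most $C|\xi|/\delta$. So \eqref{eq:lambda} and \eqref{eq:cost} imply
\begin{equation}\label{eq:euclid}
\int_U\bigl(\delta^{-2}A(\xi,\xi)+\delta^{-1}(p-T\nu_2)^2\bigr)dA\leq Cw.
\end{equation}
Finally,
\begin{equation}\label{eq:tilt}
|\nu'|\leq C\bigl(|p-T\nu_2|+w\bigr)\quad\text{on }U.
\end{equation}
If $\nu_2>0$, this follows from \eqref{eq:p} and \eqref{eq:tau}. If $\nu_2\leq0$, then $p\leq\frac12|\nu'|+w$, and \eqref{eq:p} gives $|\nu'|\leq Cw$.

\smallskip
\textbf{Step 5: The limiting thickness vanishes at the boundary}

For small $a\geq0$, parametrize an arc of the ellipse $1-x_1^2-x_2^2=a(1+x_2)^2$ by the polar angle:
\[
\gamma_a(\vartheta),\qquad\vartheta\in I:=\bigl[\tfrac\pi2-\tfrac15,\tfrac\pi2+\tfrac15\bigr].
\]
We claim that
\begin{equation}\label{eq:vanish}
\int_It(\gamma_a(\vartheta))\,d\vartheta\leq C\sqrt a\qquad(a>0).
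\end{equation}
Fix $a$, and put $s:=\sqrt{8a}$ and $U_s:=U\cap\{\delta\leq s\}$. The area of $U_s$ is at most $Cs^2+o(1)$. Call a function \emph{small} if the integral of its absolute value over $U_s$ is at most $(Cs+o(1))w$, with $C$ independent of $s$.

By \eqref{eq:coarea}, \eqref{eq:euclid} and \eqref{eq:tilt}, the functions $x_3$, $\delta^2|\nu'|$, $|\nu'|^2$ and $A(\xi,\xi)$ are small. By the Cauchy--Schwarz inequality, so are $A(\xi,\nu\times e_3)$ and $\sqrt{w|\nu'|}$. Moreover $\xi_3=\nu_1x_2-\nu_2x_1+O(\delta^2|\nu'|)$, and \eqref{eq:p} gives
\[
(\nu_1x_2-\nu_2x_1)^2\leq2|\nu'|\bigl(|\nu'|-x_1\nu_1-x_2\nu_2\bigr)\leq o(1)|\nu'|^2+4w|\nu'|.
\]
Hence $\xi_3$ is small too.

We differentiate $\xi_3\nu_3$ along $\xi$. We have $D_\xi\nu=A\xi$, and
\begin{align*}
(\nu\times\xi)_3&=(\nu\cdot n)\nu_3-x_3,\\
(A\xi\times n)_3&=-\nu_3A(\xi,\xi)+(\nu\cdot n)A(\xi,\nu\times e_3),\\
\xi_3(A\xi)_3&=|\nu'|^2A(\xi,\xi)-\bigl(\xi\cdot(\nu\times e_3)\bigr)A(\xi,\nu\times e_3).
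\end{align*}
Together with \eqref{eq:n} and $\nu\cdot n=p+O(\delta^2|\nu'|)$, these identities show that $D_\xi(\xi_3\nu_3)-p$ is small.

On $\{x_2>0\}$ take a cutoff $\zeta=\zeta_1(\delta^2/s^2)\zeta_2(x_1)\geq0$, where $\zeta_1,\zeta_2$ are fixed smooth functions. Choose them so that $\zeta=1$ when $\delta^2\leq s^2/2$ and $|x_1|\leq1/5$, and $\zeta=0$ when $\delta\geq s$ or $|x_1|\geq1/4$. By \eqref{eq:n}, $D_\xi\zeta$ and $\dv_\Gamma\xi=-\nu\cdot\operatorname{curl}n$ are bounded independently of $s$. Integration by parts now gives
\[
\int_U\zeta p\,dA\leq(Cs+o(1))w.
\]
The solid angle element at the origin is $p|x|^{-3}dA$. A ray from the origin through a vertical chord of $\Omega$ over $\gamma_a(I)$ leaves $\Omega$ at a point where $\zeta=1$. These rays fill a solid angle of at least $C^{-1}\int_It_\Omega(\gamma_a)\,d\vartheta$. Dividing by $w$ and passing to the limit proves \eqref{eq:vanish}.

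\smallskip
\textbf{Step 6: The contradiction}

Over a compact subset of the open unit disk with $x_2>9/10$, the surface $\Gamma$ consists of a concave graph and a convex graph, with heights and slopes $O(w)$. There $T\to-1$, so $n$ tends to $n_0:=x+\delta^2(1+x_2)^{-1}e_2$, which is normal to the ellipses $\gamma_a$. Thus $\xi\to\pm e_3\times n_0$. The Hessians of the two graphs, divided by $w$, converge weakly as measures. For small $a$, the ratios $\delta^2/a$ and $dx_1dx_2/(da\,d\vartheta)$ are bounded above and below. So \eqref{eq:euclid} implies, for some $a_0>0$,
\begin{equation}\label{eq:finite}
\iint_{(0,a_0)\times I}\frac{-D^2t(\gamma_a',\gamma_a')}{a}\,da\,d\vartheta<\infty,
\end{equation}
where $-D^2t$ is understood as a non-negative measure.

Write $\gamma_a''=-b_1\gamma_a+b_2\gamma_a'$. The coefficients are smooth up to $a=0$, where $b_1=1$. Concavity gives $-x\cdot Dt\geq t(0)-t$. Hence, as distributions in $(a,\vartheta)$,
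\[
-D^2t(\gamma_a',\gamma_a')\geq b_1\bigl(t(0)-t\bigr)+b_2\,\p_\vartheta t-\p_\vartheta^2t.
\]
Integrate in $\vartheta$ against a fixed smooth bump function supported in the interior of $I$, and move the derivatives onto the bump function and $b_2$. By \eqref{eq:t} and \eqref{eq:vanish}, the right side contributes at least $C^{-1}-C\sqrt a$. Since $\int_0da/a$ diverges, this contradicts \eqref{eq:finite}.
\end{proof}

\section{Comparison of Theorem \ref{thm:main} with Inequality \eqref{eq:hong}}\label{sec:compare}

By Corollary \ref{cor:main}, inequality \eqref{eq:main} is strictly stronger than \eqref{eq:gs} for every area. For the volume-dependent bound \eqref{eq:hong} we have the following.

\begin{prop}
Theorem \ref{thm:main} gives a strictly larger lower bound than \eqref{eq:hong} in each of these cases:
\begin{enumerate}[(a)]
\item $S\leq2\pi$ and $\Omega$ is not isometric to a ball in $\HH^3$;
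\item $\eta(V)<\sqrt{\pi-3}\,S$;
\item $\eta(V)\leq bS$ for a constant $b<1$, and $S$ is sufficiently large in terms of $b$.
\end{enumerate}
\end{prop}

\begin{proof}
Case (a) follows from Kleiner's theorem, and (b) follows from \eqref{eq:cor}. For (c), put $c:=2V/S$. A ball of radius $r$ in $\HH^3$ satisfies $0\leq\eta(V)-2V\leq4\pi r$. So $c\leq b$, and $\eta(V)/S=c+o(1)$ uniformly as $S\to\infty$. The right side of \eqref{eq:hong} is therefore $(\sqrt{2+2c^2}+o(1))S$, while that of \eqref{eq:main-vol} exceeds $Q(c)S$. By \eqref{eq:q},
\[
Q(c)^2-2-2c^2\geq\Bigl(c+\frac3{2+c}\Bigr)^2-2-2c^2=\frac{(1-c^2)(1+4c+c^2)}{(2+c)^2},
\]
which has a positive lower bound on $[0,b]$.
\end{proof}

Finally, \eqref{eq:main} is attained by balls for $S\leq2\pi$. For $2\pi<S<8$, its right side exceeds $0.96\,D(S)$. For $S\geq8$, minimizing the quotient gives
\[
\frac{\frac\pi2S+4\pi}{D(S)}\geq\sqrt{1-\Bigl(1-\frac2\pi\Bigr)^2}>0.93.
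\]
Thus \eqref{eq:main} is within $7\%$ of the best possible bound in terms of area, both in $\HH^3$ and among all Cartan-Hadamard 3-spaces with $K\leq-1$.

\end{document}
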